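\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{defn}{Definition}[section]
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}

\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\F}{\mathbb F}
\newcommand{\ca}{\mathfrak a}

\begin{document}

\title{Modular symbols modulo $p$ and Eisenstein series of large level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Goldfeld related Szpiro's conjecture to the behaviour of modular symbols as the level grows \cite{G1}, and he introduced Eisenstein series formed with modular symbols to study their distribution \cite{G2}. The subject has since been developed through perturbations of the Laplacian \cite{PR}, shifted convolution sums \cite{BD}, transfer operators \cite{LS} and the congruence subgroup property \cite{HY}. A guiding problem is the conjecture of Mazur and Rubin (see \cite{LS}, Conjecture B) that the normalized symbols $[a/c]$ of an elliptic curve $E/\mathbb Q$ become equidistributed modulo a prime $p$ as $c\to\infty$. This is known on average over $c$ (\cite{LS}, \cite{CN}), and every class is attained when $c$ is a high power of a fixed prime \cite{HY}. In these results the curve is fixed. They do not say how large $c$ must be in terms of the conductor $N$.

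In this paper we prove an equidistribution theorem which is uniform in the curve. Let $p\ge5$, let $E[p]$ be irreducible, and suppose that $E$ has good reduction with $a_\ell=\pm2$ at $\ell=2$ or at $\ell=3$. This local condition holds for a positive proportion of all curves. We show (Theorem \ref{main}) that, for each divisor $Q$ of $N$,
$$
\sum_{c\le X,\ Q\mid c}\ \max_{b}\Big|\#\big\{a\in(\mathbb Z/c)^\times:[a/c]\equiv b \bmod p\big\}-\frac{\varphi(c)}p\Big|
\ll_p \frac{X^2}{Q}\Big(\frac{NQ}{X^2}\Big)^{\kappa/p^2}\log N .
$$
Here $\kappa>0$ is absolute and the implied constant depends only on $p$. Taking $Q=1$, we see that the conjecture holds for almost every individual denominator once the denominators exceed $\sqrt N$ by a power of $\log N$. The case $Q=N$ is that of the symbols $\langle f,\g\rangle$, $\g\in\G_0(N)$, of \cite{G2} and \cite{BD}. There the range is $X>N(\log N)^{A}$, which is best possible apart from the logarithm.

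The uniformity comes from a general property of modular curves: a Hecke eigenclass modulo $p$ cannot be sparse. For instance, let $N$ be odd and consider a non-zero cohomology class, over any field, which is an eigenvector of $T_2$ with eigenvalue other than $0,\pm1$. Then an absolute positive proportion of its Manin symbols are non-zero (Theorem \ref{manin}). Over $\F_p$, the Laplacian twisted by the associated character has a spectral gap independent of $N$ (Theorem \ref{gap}). This extends Selberg's theorem to a family of characters which are in general not congruence characters. The class dual to a short closed geodesic shows that neither statement holds without the Hecke condition.

The difficulty is that a cocycle satisfies the Hecke relation only modulo $p$ and only up to a coboundary. If the cocycle is sparse, Selberg's theorem shows that this coboundary comes from an almost constant function. The error therefore does not grow when the cocycle is integrated along longer and longer paths, whereas the support does. By continuity we obtain an approximate eigenfunction on $\G_0(N)\backslash\mathrm{PSL}_2(\mathbb R)$ whose support has any prescribed small measure, and this contradicts the bound of Kim and Sarnak. The last step draws on ideas from graph theory. The use of expansion to exclude sparse solutions of linear equations comes from expander codes \cite{SS}, our count of non-backtracking paths is that of \cite{AHL}, and small subgraphs are compared with the spectrum in \cite{Ka} and \cite{HMMP}.

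We first prove the two theorems on eigenclasses. We then follow \cite{CN} in using Eisenstein series twisted by a character, and bound sums of their Kloosterman sums uniformly in the level. Applying this bound to old classes of auxiliary levels separates the individual denominators.

Our results fall short of the conjecture in two respects. First, we obtain almost all denominators. For a prescribed denominator we only prove non-vanishing for a positive proportion of the symbols, under the conditions of Corollary \ref{single}. Second, the condition at $2$ or $3$ is needed for unconditional results. Under the Ramanujan conjecture for Maass forms, any prime $\ell\nmid N$ with $p\nmid a_\ell$ can be used, and the constants then depend on $\ell$.

\section{Modular symbols modulo $p$}

We view $G=\mathrm{PSL}_2(\mathbb R)$ as the group of real matrices of positive determinant modulo scalars, and $\G=\G_0(N)$ as a subgroup of $G$. Its index in $\mathrm{PSL}_2(\mathbb Z)$ is $I_N=N\prod_{q\mid N}(1+1/q)$. We write $e(x)=e^{2\pi ix}$ and
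$$R_m=\Big\{\begin{pmatrix}a&b\\0&d\end{pmatrix}: a,b,d\in\mathbb Z,\ ad=m,\ 0\le b<d\Big\}.$$

Let $\F$ be a finite or countable field. A \emph{symbol of level $N$} is a map $\psi:\mathbb P^1(\mathbb Q)\to\F$ such that
\begin{equation}\label{symbol}
\psi(\g r)=\psi(r)+\psi(\g\infty)\qquad(\g\in\G,\ r\in\mathbb P^1(\mathbb Q)).
\end{equation}
Then $\psi(\infty)=0$ and $\psi(r+1)=\psi(r)$. The \emph{class} of $\psi$ is the homomorphism $\g\mapsto\psi(\g\infty)$. It vanishes on parabolic elements. The \emph{Manin symbols} of $\psi$ are the $I_N$ values $\psi(g\infty)-\psi(g0)$, for $g\in\G\backslash\mathrm{PSL}_2(\mathbb Z)$.

Let $\ell\nmid N$ be prime. For $\g\in\G$ and $\alpha\in R_\ell$, write $\alpha\g=\g_\alpha\alpha'$ with $\g_\alpha\in\G$ and $\alpha'\in R_\ell$. The Hecke operator acts on $\xi\in\mathrm{Hom}(\G,\F)$ and on symbols by
$$(T_\ell\xi)(\g)=\sum_{\alpha\in R_\ell}\xi(\g_\alpha),\qquad (T_\ell\psi)(r)=\sum_{\alpha\in R_\ell}\psi(\alpha r).$$
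If $\psi$ has class $\xi$, then $T_\ell\psi$ has class $T_\ell\xi$.

\medskip\noindent\textbf{Spectral bounds.}
Let $Y=\G\backslash G$, with its invariant probability measure $\mu$, and let $\pi(h)$ denote right translation by $h\in G$. Let $B$ be the set of $h\in G$ which move the point $i$ of the upper half-plane $\mathbb H$ by a distance at most $1$. We write $\mathbb E_h$ for the Haar average over $B$.

The operator $\mathbb E_h\pi(h)$ is the projection onto functions on $\G\backslash\mathbb H$, followed by averaging over discs of radius $1$. By Selberg's bound $3/16$ for the non-zero spectrum of $\G\backslash\mathbb H$ \cite{Se}, its norm on functions of mean zero is at most an absolute constant less than $1$. Hence there is an absolute $C_0$ such that
\begin{equation}\label{selberg}
\|F\|^2-\Big|\int_YF\,d\mu\Big|^2\le C_0\,\mathbb E_h\|\pi(h)F-F\|^2\qquad(F\in L^2(Y)).
\end{equation}

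For a function $F$ on $Y$, put $T_{\ell^n}F(\G g)=\sum_{\alpha\in R_{\ell^n}}F(\G\alpha g)$. On the functions of mean zero in $L^2(Y)$ we have
\begin{equation}\label{ks}
\|T_{\ell^n}\|\le(n+1)\,\ell^{\,n(1/2+\theta)}
\end{equation}
with $\theta=7/64$. This is the theorem of Kim and Sarnak \cite{KS} for Maass cusp forms and that of Deligne \cite{De} for holomorphic ones, and it is elementary for Eisenstein series. The Ramanujan conjecture at $\ell$ asserts \eqref{ks} with $\theta=0$.

\begin{defn}
For a prime $\ell$ and $\lambda\in\F$, we call $(\ell,\lambda)$ \emph{admissible} in each of the following cases:
\begin{enumerate}
\item[(i)] $\ell=2$ and $\lambda^2\notin\{0,1\}$;
\item[(ii)] $\ell=3$ and $\lambda^2\notin\{0,1,2\}$;
\item[(iii)] $\lambda\ne0$ and the Ramanujan conjecture holds at $\ell$.
\end{enumerate}
An \emph{admissible class} is a non-zero $\xi\in\mathrm{Hom}(\G,\F)$ with $T_\ell\xi=\lambda\xi$ for an admissible pair $(\ell,\lambda)$ with $\ell\nmid N$.
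\end{defn}

In what follows, all constants are absolute in cases (i) and (ii) and depend only on $\ell$ in case (iii), unless a dependence on $p$ is indicated.

Put $k=3,4,2$ in the three cases respectively, and take $\theta=0$ in case (iii). The trees with one, two and three vertices have characteristic polynomials $x$, $x^2-1$ and $x(x^2-2)$. So $\lambda$ is not an eigenvalue of any tree with fewer than $k$ vertices. Moreover
\begin{equation}\label{margin}
\frac{\ell+1}{2\ell+2/k}>\frac12+\theta,
\end{equation}
because $9/14$ and $8/13$ exceed $39/64$, and $(\ell+1)/(2\ell+1)>1/2$.

\medskip\noindent\textbf{The Hecke graph.}
Join each $\G g\in Y$ to the points $\G\alpha g$, $\alpha\in R_\ell$. Let $\tilde\G$ be the group generated by $\G$ and $R_\ell$. It acts freely on $G$, so the component $[x]$ of any $x\in Y$ is a copy of $\G\backslash\tilde\G$. This is the $(\ell+1)$-regular tree of $\mathrm{PGL}_2(\mathbb Q_\ell)$. The pairs of points at distance $n$ are parametrized by $\G_0(N\ell^n)\backslash G$, and the Atkin--Lehner involution at $\ell$ exchanges the two points. Therefore, for measurable $w\ge0$,
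\begin{equation}\label{transport}
\int_Y\sum_{y\in[x]}w(x,y)\,d\mu(x)=\int_Y\sum_{y\in[x]}w(y,x)\,d\mu(x).
\end{equation}
For a measurable $\Phi:Y\to\F$ we write $|\Phi|_0=\mu\{x:\Phi(x)\ne0\}$. By \eqref{transport} we have $|T_\ell\Phi|_0\le(\ell+1)|\Phi|_0$.

\begin{prop}\label{functions}
There is a constant $\epsilon\in(0,1/2)$ with the following property. If $(\ell,\lambda)$ is admissible, $\ell\nmid N$, and $\Phi:Y\to\F$ satisfies $|\Phi|_0=\epsilon$, then
$$|T_\ell\Phi-\lambda\Phi|_0>\epsilon^2.$$
\end{prop}

\begin{proof}
Let $S=\{\Phi\ne0\}$ and $D=\{T_\ell\Phi\ne\lambda\Phi\}$. We assume that $\mu(S)=\epsilon$ and $\mu(D)\le\epsilon^2$, and derive a contradiction for small $\epsilon$.

Consider first the graph induced on $S$, and let $d_S(x)$ be the degree of $x$ in it. On a finite component which avoids $D$, the function $\Phi$ is an eigenvector with eigenvalue $\lambda$. So every component with fewer than $k$ vertices meets $D$. By \eqref{transport}, these components have total measure at most $k\epsilon^2$. A component with $j\ge k$ vertices has mean degree $2-2/j\ge2-2/k$.

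On the union of the infinite components, the mean degree is at least $2$. Indeed, delete all leaves of such a component, and repeat this indefinitely. Assign to each deleted vertex the edge deleted with it. A vertex which is never deleted has at least two neighbours which are never deleted, and we assign to it half of each edge leading to them. Every vertex receives at least one edge in total, and the claim follows from \eqref{transport}. Altogether,
\begin{equation}\label{degree}
\int_Sd_S\,d\mu\ge\Big(2-\frac2k\Big)(\epsilon-k\epsilon^2).
\end{equation}

Now let $H$ be the graph formed by all edges with at least one end in $S$. Let $V$ be its set of vertices and $d(x)$ the degree in $H$. Then $d=\ell+1$ on $S$ and $\mu(V)\le(\ell+2)\epsilon$. A vertex of degree $1$ lies outside $S$ and has exactly one neighbour in $S$, so it belongs to $D$.

We measure a set of oriented edges by integrating, over $x\in Y$, the number of its members with tail $x$. By \eqref{transport} we may use heads instead. The oriented edges of $H$ have total measure
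$$m=\int_Vd\,d\mu=2(\ell+1)\epsilon-\int_Sd_S\,d\mu .$$
By \eqref{degree}, the proportion of them with head in $S$ is
$$\frac{(\ell+1)\epsilon}{m}\ge\beta(\epsilon):=\frac{\ell+1}{2\ell+2/k+2k\epsilon}.$$

Choose an oriented edge $e_1$ of $H$ at random and continue it to a walk $e_1,\dots,e_n$ in $H$ as follows. At a vertex of degree at least $2$, leave by one of the other edges, chosen uniformly. At a vertex of degree $1$, turn back. At each vertex, the transition matrix from incoming to outgoing edges is doubly stochastic, so all $e_i$ have the same distribution.

Let $y_i$ be the head of $e_i$, and let $J$ be the number of $i\le n-1$ with $y_i\in S$. Then $\mathbb EJ\ge(n-1)\beta(\epsilon)$. The event $\Omega$ that the walk never turns back fails with probability at most $n\mu(D)/m\le n\epsilon$. Given $e_1$, a non-backtracking path has probability $\prod_{i<n}(d(y_i)-1)^{-1}\le\ell^{-J}$. Let $W$ be the integral over $x\in Y$ of the number of non-backtracking paths of length $n$ in $H$ starting at $x$. By Jensen's inequality,
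$$W\ge m\,\mathbb E\big(1_\Omega\,\ell^J\big)\ge m\big(\ell^{(n-1)\beta(\epsilon)}-n\epsilon\,\ell^n\big).$$

On the other hand, the paths starting at $\G g$ end at distinct points of $V$ of the form $\G\alpha g$, $\alpha\in R_{\ell^n}$. Since $\#R_{\ell^n}\le2\ell^n$, the bound \eqref{ks} gives
$$W\le\langle T_{\ell^n}1_V,1_V\rangle\le2\ell^n\mu(V)^2+(n+1)\ell^{n(1/2+\theta)}\mu(V).$$
As $\mu(V)\le m$, we obtain
$$\ell^{(n-1)\beta(\epsilon)}\le(n+1)\ell^{n(1/2+\theta)}+(n+2\ell+4)\,\ell^n\epsilon .$$
By \eqref{margin} we can fix $n$ so that this inequality is false at $\epsilon=0$. It is then false for all sufficiently small $\epsilon$.
\end{proof}

\noindent\textbf{From functions to cohomology.}
A \emph{primitive} of $\xi\in\mathrm{Hom}(\G,\F)$ is a measurable $u:G\to\F$ with $u(\g g)=u(g)+\xi(\g)$ for $\g\in\G$. Primitives can be prescribed freely on a fundamental domain. For each $h\in G$, a primitive gives a function on $Y$,
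$$\Phi_h(\G g)=u(gh)-u(g),$$
and we define the \emph{cost} of $u$ to be $\mathcal C(u)=\mathbb E_h|\Phi_h|_0$.

\begin{prop}\label{cost}
Every primitive $u$ of an admissible class $\xi$ satisfies $\mathcal C(u)\gg1$.
\end{prop}

\begin{proof}
Since $T_\ell\xi=\lambda\xi$, the function
$$b(g)=\sum_{\alpha\in R_\ell}u(\alpha g)-\lambda u(g)$$
is left $\G$-invariant. For all $h\in G$ we have
\begin{equation}\label{cobound}
T_\ell\Phi_h-\lambda\Phi_h=\pi(h)b-b .
\end{equation}
In particular $\mathbb E_h|\pi(h)b-b|_0\le(\ell+2)\mathcal C(u)$.

Let $\mu_j$ be the measure of the set $\{b=j\}$, for $j\in\F$. We apply \eqref{selberg} to the indicator function of this set and sum over $j$. This gives
$$1-\max_j\mu_j\le\sum_j(\mu_j-\mu_j^2)\le2C_0(\ell+2)\,\mathcal C(u).$$
So $b$ is constant outside a set of at most this measure. Returning to \eqref{cobound}, we find that
\begin{equation}\label{allh}
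|T_\ell\Phi_h-\lambda\Phi_h|_0\le4C_0(\ell+2)\,\mathcal C(u)\qquad\text{for every }h\in G.
\end{equation}

We claim that $|\Phi_h|_0=\epsilon$ for some $h\in G$, with $\epsilon$ as in Proposition \ref{functions}. Let $\G$ act on the space $L^2(\F)$ of square-summable complex functions on $\F$ through translation by $\xi$. Consider the induced unitary representation of $G$, on equivariant functions $v:G\to L^2(\F)$ with $\int_Y\|v\|^2d\mu<\infty$. Let $v_0(g)$ be the indicator function of the point $u(g)$. Then
$$\langle\pi(h)v_0,v_0\rangle=1-|\Phi_h|_0 .$$
Thus $|\Phi_h|_0$ is continuous in $h$ and vanishes at $h=1$.

If the claim were false, then, $G$ being connected, we would have $|\Phi_h|_0<\epsilon$ for all $h$. Let $v$ be the element of least norm in the closed convex hull of the orbit of $v_0$. It is $G$-invariant, and $\langle v,v_0\rangle\ge1-\epsilon>1/2$. By invariance, $v$ is almost everywhere equal to a single $w\in L^2(\F)$. We have $w\ge0$ and $\sum_jw(j)\le1$, and $w$ is invariant under translation by the non-zero group $\xi(\G)$. Hence $w\le1/2$ everywhere, so $\langle v,v_0\rangle\le1/2$. This contradiction proves the claim.

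For such an $h$, Proposition \ref{functions} and \eqref{allh} give $\mathcal C(u)>\epsilon^2/(4C_0(\ell+2))$.
\end{proof}

\begin{thm}\label{manin}
There is a constant $\delta>0$ such that every symbol of level $N$ with admissible class has at least $\delta I_N$ non-zero Manin symbols.
\end{thm}

\begin{proof}
Let $\mathcal F=\{z\in\mathbb H:|z-n|>1\text{ for all }n\in\mathbb Z\}$. For $r=g\infty$, $g\in\mathrm{PSL}_2(\mathbb Z)$, put $\mathcal F_r=g\mathcal F$. These sets are disjoint. Their complement is the union of the translates of the arc $A=\{|z|=1,\ |\mathrm{Re}\,z|\le1/2\}$, and $gA$ separates $\mathcal F_{g\infty}$ from $\mathcal F_{g0}$.

Given the symbol $\psi$, set $u(g)=\psi(r)$ for $g\in G$ with $gi\in\mathcal F_r$. By \eqref{symbol} this defines, up to a null set, a primitive of the class of $\psi$. If $h\in B$ and $u(gh)\ne u(g)$, then $gi$ lies within distance $1$ of an arc whose Manin symbol is non-zero. The $1$-neighbourhood of $A$ has finite area, and $\G\backslash\mathbb H$ has area $\pi I_N/3$. So if there are $n$ non-zero Manin symbols, then $\mathcal C(u)\ll n/I_N$. The theorem follows from Proposition \ref{cost}.
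\end{proof}

For a unitary character $\chi$ of $\G$, let $L^2(\G\backslash\mathbb H;\chi)$ be the space of square integrable $F$ with $F(\g z)=\chi(\g)F(z)$. The Laplacian $\Delta=-y^2(\partial_x^2+\partial_y^2)$ is essentially self-adjoint on the smooth functions in this space with compact support modulo $\G$.

\begin{thm}\label{gap}
There is a constant $\kappa_1\in(0,1]$ with the following property. Let $p$ be a prime, let $\xi\in\mathrm{Hom}(\G_0(N),\F_p)$ be an admissible class, and let $\chi=e(\xi/p)$. Then the spectrum of $\Delta$ on $L^2(\G_0(N)\backslash\mathbb H;\chi)$ is contained in $[\kappa_1/p^2,\infty)$.
\end{thm}

\begin{proof}
Let $F$ be smooth with compact support modulo $\G$, and lift it to $G$ by $F(g)=F(gi)$. All norms are taken with respect to $\mu$. Suppose that $\|F\|=1$, and put $\tau=\|\nabla F\|$, with the hyperbolic gradient. We must show that $\tau\gg1/p$.

Integrating the gradient along geodesics gives $\|\pi(h)F-F\|\le\tau$ for $h\in B$. The same holds for $|F|$. By \eqref{selberg},
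$$\big\||F|-1\big\|^2=2-2\int_Y|F|\,d\mu\le2C_0\tau^2 .$$
Put $F_1=F/|F|$ where $F\ne0$. Elsewhere put $F_1=e(u_0/p)$, for some primitive $u_0$ of $\xi$. Then $|F_1|=1$, $F_1$ transforms by $\chi$, and $\|F_1-F\|\ll\tau$. Therefore $\|\pi(h)F_1-F_1\|\ll\tau$ for $h\in B$.

The function $F_1^p$ is $\G$-invariant, and $\|\pi(h)F_1^p-F_1^p\|\ll p\tau$ for $h\in B$. After multiplying $F_1$ by a constant of modulus $1$, we may assume that $\int F_1^p\,d\mu\ge0$. Then \eqref{selberg} gives $\|F_1^p-1\|\ll p\tau$. Write $F_1^p=e(\vartheta)$ with $\vartheta:Y\to(-\frac12,\frac12]$, so that $\|\vartheta\|\ll p\tau$.

The values of $F_1e(-\vartheta/p)$ are $p$-th roots of unity. This function therefore equals $e(u/p)$ for a primitive $u$ of $\xi$, and $\|e(u/p)-F_1\|\ll\tau$. Distinct $p$-th roots of unity are at distance at least $4/p$, so
$$\mathcal C(u)\le\frac{p^2}{16}\,\mathbb E_h\big\|\pi(h)e(u/p)-e(u/p)\big\|^2\ll p^2\tau^2 .$$
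Proposition \ref{cost} completes the proof.
\end{proof}

\noindent\textbf{Remark.} Fix $p$ and an admissible pair $(\ell,\lambda)$ with $\lambda\in\F_p$. Let $\G'(N)$ be the common kernel of the whole $\lambda$-eigenspace of $T_\ell$ in $\mathrm{Hom}(\G_0(N),\F_p)$. Decomposing into characters, we see that the non-zero spectrum of $\G'(N)\backslash\mathbb H$ is at least $\min(3/16,\kappa_1/p^2)$ for all $N$ prime to $\ell$, however large the eigenspace is. The exclusion of $\lambda=0$ is inherent in our method: Ramanujan graphs can have sparse eigenvectors with eigenvalue $0$ \cite{KK}.

\section{Eisenstein series and equidistribution}

Let $\psi$ be a symbol of level $M$ with values in $\F_p$ and with class $\xi$. In this section we use the unnormalized measure $dx\,dy/y^2$. We consider the sums
$$K(c;\psi)=\sum_{a\in(\mathbb Z/c)^\times}e\big(\psi(a/c)/p\big)\qquad(c\ge1).$$
They are made up of the Kloosterman sums in the constant terms of the Eisenstein series
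$$\mathcal E(z,s)=\sum_{\g\in\G_\infty\backslash\G_0(M)}e\big(\xi(\g)/p\big)\,\mathrm{Im}(\g z)^s\qquad(\mathrm{Re}(s)>1),$$
which transforms by the character $\chi=e(-\xi/p)$. We continue this series by the method of \cite{CdV}. The cut-off is placed at height $1/M$, which gives the correct dependence on the level.

\begin{prop}\label{sums}
Suppose that $\xi$ is admissible, and put $\rho=\kappa_1/(2p^2)$. For each $Q\mid M$ and $X\ge1$,
$$\sum_{c\le X,\ Q\mid c}K(c;\psi)\ll_p\frac{X^2}Q\Big(\frac{I_M}M\Big)^{1/6}\Big(\frac{MQ}{X^2}\Big)^{\rho/3}.$$
\end{prop}

\begin{proof}
Write $s=\sigma+it$, and note that $\rho\le1/8$. Fix a smooth $\omega:(0,\infty)\to[0,1]$ which is $0$ on $(0,1]$ and $1$ on $[2,\infty)$. Set
$$P(z,s)=\sum_{\g\in\G_\infty\backslash\G_0(M)}e\big(\xi(\g)/p\big)\,\omega\big(M\,\mathrm{Im}(\g z)\big)\,\mathrm{Im}(\g z)^s .$$
At each $z$, at most one term is non-zero. The function $H_s=(\Delta-s(1-s))P(\cdot,s)$ is supported on the image of the strip $1/M\le y\le2/M$. For $1-\rho\le\sigma\le2$ it is $\ll|s|M^{-\sigma}$ there, so that $\|H_s\|\ll|s|M^{1/2-\sigma}$.

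For $\sigma>1$ the difference $\mathcal E-P$ is square integrable, and therefore equals
$$U_s:=-\big(\Delta-s(1-s)\big)^{-1}H_s .$$
By Theorem \ref{gap}, the spectrum of $\Delta$ lies in $[2\rho,\infty)$. For $\sigma\ge1-\rho$, the point $s(1-s)$ is at distance at least $\rho/2$ from this interval: consider its real part if $t^2\le\rho/2$, and its imaginary part otherwise. Hence $U_s$ is holomorphic on a neighbourhood of that half-plane, and
\begin{equation}\label{resolvent}
\|U_s\|\ll_p|s|\,M^{1/2-\sigma}\qquad(1-\rho\le\sigma\le2).
\end{equation}

The reduced fractions $a/c$ with $Q\mid c$, together with $\infty$, form the orbit $\G_0(Q)\infty$. Let $\ca=g_\ca\infty$, with $g_\ca\in\G_0(Q)$ and $g_\infty=1$, run through representatives of the $\G_0(M)$-orbits in it. Let $w_\ca$ be the width of $\ca$, so that $\sum_\ca w_\ca=I_M/I_Q$. Put
$$Z_\ca(s)=\sum_{a/c}e\Big(\frac{\psi(a/c)-\psi(\ca)}p\Big)c^{-2s},$$
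where $a/c$ runs modulo $1$ through the finite points of $\G_0(M)\ca$. Then
$$Z(s):=\sum_{Q\mid c}K(c;\psi)c^{-2s}=\sum_\ca e\big(\psi(\ca)/p\big)Z_\ca(s).$$

We unfold the constant terms at $\ca$ on both sides of $\mathcal E=U_s+P$. For $y\ge2/Q$ we have $\omega(My)=1$, so the terms $y^s$ at $\ca=\infty$ cancel. For such $y$ and $\sigma>1$ we obtain
\begin{equation}\label{constant}
\sqrt\pi\,\frac{\G(s-\frac12)}{\G(s)}\,Z_\ca(s)\,y^{1-s}=\int_0^{w_\ca}U_s\big(g_\ca(x+iy)\big)\,dx+P_\ca(y,s),
\end{equation}
where
$$P_\ca(y,s)=\sum_{a/c}e\Big(\frac{\psi(a/c)-\psi(\ca)}p\Big)\int_{-\infty}^\infty\omega\Big(\frac{My}{c^2(x^2+y^2)}\Big)\frac{y^s\,dx}{c^{2s}(x^2+y^2)^s}.$$
Only $c\le\sqrt{MQ}$ contribute here, and $P_\ca$ is entire in $s$. On the line $\sigma=1-\rho$ we have
\begin{equation}\label{short}
\sum_\ca|P_\ca(y,s)|\ll y^{\rho}\sum_{c\le\sqrt{MQ},\ Q\mid c}c^{2\rho-1}\ll_p y^{\rho}\,\frac{(MQ)^\rho}Q .
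\end{equation}

Multiply \eqref{constant} by $y^{s-1}$ and integrate against $dy/y^2$ over $[2/Q,3/Q]$, an interval of mass $Q/6$. The resulting formula continues $Z_\ca(s)$ holomorphically to $\sigma\ge1-\rho$, with growth $O(|s|^{3/2})$ for fixed $M$.

For $\g\in\G_0(Q)$ not fixing $\infty$ we have $\mathrm{Im}(z)\,\mathrm{Im}(\g z)\le Q^{-2}$. The regions
$$g_\ca\{0\le x<w_\ca,\ 2/Q\le y\le3/Q\}$$
therefore embed disjointly in $\G_0(M)\backslash\mathbb H$. Their total area is $QI_M/(6I_Q)\le I_M$. By Cauchy's inequality, \eqref{resolvent}, \eqref{short} and Stirling's formula, we have on $\sigma=1-\rho$
\begin{equation}\label{Zbound}
Z(s)\ll_p|s|^{1/2}\Big(Q^{\rho-1}I_M^{1/2}\|U_s\|+\frac{(MQ)^\rho}Q\Big)\ll_p|s|^{3/2}\Big(\frac{I_M}M\Big)^{1/2}\frac{(MQ)^\rho}Q .
\end{equation}

Put $\eta=(I_M/M)^{1/6}(MQ/X^2)^{\rho/3}$. If $\eta>1$, the proposition follows from $|K(c;\psi)|\le c$. Otherwise choose a smooth $W:[0,\infty)\to[0,1]$ which is $1$ on $[0,1]$ and $0$ beyond $1+\eta$, with $W'''\ll\eta^{-3}$. Its Mellin transform satisfies $\widetilde W(2s)\ll\eta^{-2}|s|^{-3}$ in our strip. Mellin inversion, a shift of contour and \eqref{Zbound} give
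$$\sum_{Q\mid c}K(c;\psi)W(c/X)=\frac1{\pi i}\int_{(1-\rho)}Z(s)\widetilde W(2s)X^{2s}\,ds\ll_p\eta\,\frac{X^2}Q .$$
The terms with $c>X$ contribute $O(\eta X^2/Q+X)$. This is acceptable because $Q/X\le(MQ/X^2)^{1/2}\le\eta$.
\end{proof}

\noindent\textbf{Elliptic curves.}
Let $E/\mathbb Q$ have conductor $N$ and newform $f(z)=\sum a_ne(nz)$. Let $[r]$ denote either the real part or the imaginary part of
$$\frac{2\pi i}{\Omega}\int_{i\infty}^rf(z)\,dz,$$
where $\Omega>0$ is chosen so that $\g\mapsto[\g\infty]$ maps $\G_0(N)$ onto $\mathbb Z$. This function satisfies \eqref{symbol}, and $T_m[\,\cdot\,]=a_m[\,\cdot\,]$ for primes $m\nmid N$.

We need Ihara's lemma in the following form (\cite{R}, \S4). Let $M\ge4$, let $n\nmid M$ be prime, and put $d_n=\left(\begin{smallmatrix}n&0\\0&1\end{smallmatrix}\right)$. Suppose that $\xi_1,\xi_2\in\mathrm{Hom}(\G_1(M),\F_p)$ vanish on parabolic elements and that $\xi_1(\g)=\xi_2(d_n\g d_n^{-1})$ for all $\g\in\G_1(M)\cap\G_0(n)$. Then $\xi_1=\xi_2=0$.

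\begin{lem}\label{ihara}
Let $p$ be an odd prime such that $E[p]$ is irreducible.
\begin{enumerate}
\item[(i)] The numbers $[r]$ are $p$-integral rationals, so they reduce to a symbol $\psi$ with values in $\F_p$.
\item[(ii)] For each multiple $M$ of $N$, the class of $\psi$ is non-zero on $\G_1(M)$.
\item[(iii)] For distinct primes $n,n'\nmid N$, the symbol $\psi_{n,n'}(r)=\psi(nr)-\psi(n'r)$ of level $Nnn'$ has non-zero class.
\end{enumerate}
\end{lem}

\begin{proof}
For each multiple $M$ of $N$ there is a prime $m\equiv1\bmod M$ with $a_m\not\equiv m+1\bmod p$. Otherwise, by Chebotarev's theorem, the absolute Galois group of $\mathbb Q(\mu_{Mp})$ would act unipotently on $E[p]$. Its fixed space would be non-zero and Galois stable, hence all of $E[p]$. The Galois image would then be abelian and would preserve the eigenlines of complex conjugation, contrary to irreducibility.

For such an $m$, each $\alpha\in R_m$ is congruent modulo $M$ to a translation. So $\alpha r$ is $\G_1(M)$-equivalent to $r$, and
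\begin{equation}\label{MD}
(a_m-m-1)[r]=\sum_{\alpha\in R_m}\big([\alpha r]-[r]\big)
\end{equation}
is a sum of integers $[\g\infty]$ with $\g\in\G_1(M)$. This proves (i). If the class of $\psi$ vanished on $\G_1(M)$, then \eqref{MD} would give $\psi=0$, contrary to the choice of $\Omega$. This proves (ii).

If $\psi_{n,n'}$ had zero class, Ihara's lemma would apply with $M=Nn'$ to the classes of $r\mapsto\psi(n'r)$ and of $\psi$. This contradicts (ii).
\end{proof}

\begin{thm}\label{main}
Let $E/\mathbb Q$ be an elliptic curve of conductor $N$, and let $p$ be an odd prime such that $E[p]$ is irreducible. Suppose that $(\ell,a_\ell\bmod p)$ is admissible for a prime $\ell\nmid N$. This is so, for example, if $p\ge5$, $\ell\in\{2,3\}$ and $a_\ell=\pm2$. Then, with $\kappa=\kappa_1/24$, for each $Q\mid N$ and $X\ge1$,
\begin{multline*}
\sum_{c\le X,\ Q\mid c}\ \max_{b}\Big|\#\big\{a\in(\mathbb Z/c)^\times:[a/c]\equiv b\bmod p\big\}-\frac{\varphi(c)}p\Big|\\
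\ll_p\frac{X^2}Q\Big(\frac{NQ}{X^2}\Big)^{\kappa/p^2}\log N .
\end{multline*}
\end{thm}

\begin{proof}
All sums over $c$ below are over $c\le X$ with $Q\mid c$. By Fourier inversion on $\F_p$, it is enough to prove the same bound for $\sum_c|K(c;j\psi)|$, for each $j\in\F_p^\times$. We may assume that $H=X^2/(NQ)\ge1$.

Put $L=\lceil H^{1/8}\rceil$, and let $\mathcal P$ consist of the $L$ smallest primes which exceed $L$ and do not divide $\ell N$. They are among the first $2L+O(\log N)$ primes, so each of them is $\ll(L\log N)^2$. Set
$$A(r)=\frac1L\sum_{n\in\mathcal P}e\big(j\psi(nr)/p\big).$$
If $n\nmid c$, multiplication by $n$ permutes $(\mathbb Z/c)^\times$. Therefore
$$\Big|K(c;j\psi)-\sum_{a\in(\mathbb Z/c)^\times}A(a/c)\Big|\le\frac{2c}L\,\#\{n\in\mathcal P:n\mid c\}.$$
The primes in $\mathcal P$ are coprime to $Q$ and exceed $L$, so the right side sums over $c$ to at most $2X^2/(QL)$. We apply Cauchy's inequality to the sum over $c$ and $a$, and expand $|A(a/c)|^2$. This gives
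\begin{equation}\label{cauchy}
\sum_c|K(c;j\psi)|\le\frac{2X^2}{QL}+\frac X{Q^{1/2}}\Big(\frac{X^2}{QL}+\max_{\substack{n,n'\in\mathcal P\\ n\ne n'}}\Big|\sum_cK(c;j\psi_{n,n'})\Big|\Big)^{1/2}.
\end{equation}

Since $\psi$ has period $1$ and $n\ne\ell$, the operator $T_\ell$ commutes with the substitution $r\mapsto nr$. Thus $j\psi_{n,n'}$ is an eigenvector of $T_\ell$ with eigenvalue $a_\ell$. Its class is non-zero by Lemma \ref{ihara}, and so it is admissible. Its level $M=Nnn'$ satisfies
$$\frac{MQ}{X^2}\ll H^{-1/2}(\log N)^4,\qquad\frac{I_M}M\ll\log N .$$
By Proposition \ref{sums}, the maximum in \eqref{cauchy} is $\ll_pX^2Q^{-1}H^{-\rho/6}\log N$. As $L^{-1}\le H^{-\rho/6}$, the right side of \eqref{cauchy} is $\ll_pX^2Q^{-1}H^{-\rho/12}\log N$. Finally, $\rho/12=\kappa/p^2$.
\end{proof}

For $X\ge Q$, the number of fractions counted in the theorem is $\gg X^2/(Q\log\log N)$. The estimate is therefore non-trivial, as $N\to\infty$, as soon as $X\ge\sqrt{NQ}\,(\log N)^{p^2/\kappa}$. For a prescribed denominator, including $c=N$ itself, Theorem \ref{manin} gives the following.

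\begin{cor}\label{single}
Let $E$, $p$ and $\ell$ be as in Theorem \ref{main}, and let $c$ be a multiple of $N$ prime to $\ell$. Then
$$\#\big\{a\in(\mathbb Z/c)^\times:[a/c]\not\equiv0\bmod p\big\}\ge\varphi(c)-(1-\delta)I_c .$$
In particular, this number is at least $\delta\varphi(c)/2$ if the sum of $1/q$ over the primes $q\mid c$ is smaller than a suitable constant.
\end{cor}

\begin{proof}
The Fricke involution of level $c$ normalizes $\G_0(c)$ and commutes with $T_\ell$. Hence $\psi^*(r)=\psi(-1/(cr))-\psi(0)$ is a symbol of level $c$, and its class is admissible by Lemma \ref{ihara}(ii). The matrices $\left(\begin{smallmatrix}0&-1\\1&a\end{smallmatrix}\right)$, for $a\in(\mathbb Z/c)^\times$, lie in distinct cosets of $\G_0(c)$. Their Manin symbols are
$$\psi^*(0)-\psi^*(-1/a)=-\psi(a/c).$$
By Theorem \ref{manin}, at most $(1-\delta)I_c$ of these vanish. The last assertion follows from $I_c/\varphi(c)=\prod_{q\mid c}(q+1)/(q-1)$.
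\end{proof}

\end{document}
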